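\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lf}{\mathbf{L}}
\newcommand{\Sf}{\mathbf{S}}
\newcommand{\Pf}{\mathbf{P}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Stable naked singularities at critical regularity for self-gravitating wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Einstein's equations coupled to a corotational wave map into the
$3$-sphere. For small coupling we show that naked singularities form from an
open set of smooth, asymptotically flat data. The set is open in the
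scale-invariant bounded variation norm, in which the naked singularities of a
scalar field are known to be unstable.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $(\mathcal M,g)$ be a four-dimensional spacetime and let
$U:\mathcal M\to\mathbb S^3\subset\R^4$ be smooth. The pair $(g,U)$ is a
\emph{self-gravitating wave map} if
\begin{equation}\label{EWM}
R_{ab}=2\alpha\,\partial_aU\cdot\partial_bU,\qquad
\Box_gU+(\partial^aU\cdot\partial_aU)U=0,
\end{equation}
where $\alpha>0$ is a dimensionless coupling constant. This is the $SU(2)$ sigma
model coupled to gravity. It satisfies the dominant energy condition. We study
\emph{corotational} solutions, written in Bondi coordinates as
\[
g=-EW\,du^2-2E\,du\,dr+r^2d\sigma_{\mathbb S^2},\qquad
U=(\theta\sin\phi,\cos\phi),\quad\theta\in\mathbb S^2,
\]
with functions $E,W,\phi$ of $(u,r)$. The level sets of $u$ are outgoing light
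cones. On the axis $r=0$ we require $\phi=0$ and $E=W=1$, so that $u$ is proper
time there. Eq.~\eqref{EWM} then reduces to
\begin{equation}\label{bondi}
\begin{gathered}
E_r=\alpha r\phi_r^2E,\qquad (rW)_r=E(1-2\alpha\sin^2\phi),\\
2r(r\phi)_{ur}=(r^2W\phi_r)_r-E\sin2\phi ,
\end{gathered}
\end{equation}
and the free datum is $f=\phi(0,\cdot)$. We call $f$ \emph{admissible} if
$f\in C^\infty([0,\infty))$, $f(0)=0$, and $(rf)'=k\pi+O(r^{-1})$ as
$r\to\infty$ for some $k\in\mathbb Z$. The last condition expresses asymptotic
flatness. The Hawking mass is $m=\frac r2(1-W/E)$, and the \emph{incoming rays}
$r_R$ are defined by
\[
r_R'(u)=-\tfrac12W(u,r_R(u)),\qquad r_R(0)=R .
\]
We parametrize the corresponding null geodesics affinely, with initial velocity
$\partial_u-\frac W2\partial_r$. Future null infinity is \emph{complete} if
their affine length in the maximal development tends to infinity with $R$, see
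\cite{Chr99b,RSR}.

For $\alpha=0$ the metric is flat, and the datum
\[
\phi_0(r):=\frac\pi2-2\arctan(1-r)
\]
evolves into the self-similar wave map of \cite{Sha,TS}, which blows up on the
axis at $u=2$. What does gravity do to this singularity? Weak cosmic censorship
would require that, for generic data, the singularity be hidden in a black hole
and null infinity be complete. For a scalar field Christodoulou \cite{Chr99}
proved that this is so, with genericity measured in the norm
\[
\|f\|_{BV(0,R)}:=\int_0^R|(rf)''(r)|\,dr .
\]
We show that for wave maps the opposite holds in the same norm.

\begin{thm}\label{main}
There is an $\varepsilon_0>0$, and for every $B>0$ an $\alpha_0>0$, with the
following property. Let $0<\alpha\le\alpha_0$ and let $f$ be admissible with
\[
\|f-\phi_0\|_{BV(0,2)}\le\varepsilon_0,\qquad \sup_{r\ge0}|(rf)'(r)|\le B .
\]
Then there are $T\in(0,\infty)$ and a unique smooth solution of
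Eq.~\eqref{bondi} on $[0,T)\times[0,\infty)$ with $\phi(0,\cdot)=f$. It is the
maximal globally hyperbolic future development of $f$ under Eq.~\eqref{EWM}, and
it has a naked singularity. More precisely:
\begin{enumerate}
\item[(i)] For some $\rho\in(\frac12,2)$ we have $r_\rho(u)\to0$ as $u\to T$,
and $\liminf_{u\to T}r^4R_{ab}R^{ab}\ge8\alpha^2$ along this ray.
\item[(ii)] As $u\to T$, $\phi(u,r_\rho(u)y)\to\phi_\alpha(y)$ uniformly in
$y\in[0,1]$, where $\phi_\alpha$ is a smooth self-similar profile that does not
depend on $f$.
\item[(iii)] The mass $m$ is bounded and $0\le 2m/r\le\frac14$. No sphere of
symmetry is trapped.
\item[(iv)] The affine lengths of the rays $r_R$, $R\ge2$, are uniformly
bounded. In particular, future null infinity is incomplete.
\end{enumerate}
\end{thm}

\subsection{Discussion}

\subsubsection{Stability of the naked singularity}
Let $\chi$ be a smooth cutoff that equals $1$ on $[0,2]$ and take
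$B=1+\sup|(r\chi\phi_0)'|$. The theorem then applies to every admissible $f$ in
a $BV(0,\infty)$ ball about $\chi\phi_0$. Data with complete null infinity are
therefore not dense among the admissible data, either in this topology or in any
finer one. Outside $[0,2]$ the data need not be close to anything.

\subsubsection{Optimality}
The $BV$ norm is invariant under the scaling $f\mapsto f(\lambda\,\cdot)$ of
Eq.~\eqref{bondi}. It cannot be replaced by a norm with supercritical scaling,
such as the energy norm. In such a norm it costs arbitrarily little to insert a
shrunken copy of $\phi_0$ near $r=0$, and this produces a singularity at an
arbitrarily early time.

\subsubsection{Absence of a blue-shift}
A wave travelling along an incoming ray is amplified by the factor
$\exp\frac12\int W_r\,du$. For a scalar field this factor diverges on the past
lightcone of a naked singularity, which is the source of the instability in
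\cite{Chr99}. For the profile $\phi_\alpha$, the derivative $W_r$ vanishes on
that cone. At critical regularity perturbations decay at no fixed rate, so it is
not obvious that they leave the integral finite. We prove that they do.

\subsubsection{Symmetry and coupling}
All solutions in this paper are corotational, and $\alpha$ is small. We make no
claim about nonsymmetric perturbations, large coupling, or extensions across
$u=T$.

\subsubsection{Broader context}
Wave maps become singular even without gravity, and some formulations of cosmic
censorship exclude such matter from the outset. Theorem \ref{main} shows that
the exclusion is necessary. It says nothing about the vacuum equations. To our
knowledge, it gives the first open set of smooth data leading to naked
singularities for matter governed by a wave equation, and the first stability
theorem for such a singularity in a scale-invariant norm.

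\subsection{Related results}
Naked singularities occur for dust \cite{Chr84}, for a scalar field
\cite{Chr94}, in vacuum \cite{RSR}, and for perfect fluids \cite{GHJ}. The
examples in \cite{Chr94,RSR} have limited regularity across the past lightcone.
Those in \cite{GHJ} are smooth, and that paper does not address their stability.
The $BV$ theory for the scalar field is developed in \cite{Chr93}, and
\cite{Chr99} proves instability in that class. Singh \cite{Singh} showed that
the linear blue-shift instability of the examples in \cite{Chr94} disappears at
higher regularity, and Zheng \cite{Zheng} recently proved a nonlinear stability
theorem for them. In view of \cite{Chr99}, such results cannot hold in $BV$.

For Eq.~\eqref{EWM}, the closest earlier work is due to Bizo\'n and Wasserman
\cite{BW00,BW02}, who found the self-similar solutions and proved their
existence. Numerical studies \cite{BW00,Husa,Lech} indicate that the ground
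state is stable when the coupling is weak. We know of no previous proof of this
at any regularity.

In flat space, corotational stability of the blowup was proved in
\cite{Don11,DSA,CDX,CDG}, and the symmetry assumption was removed in \cite{DM}.
Stability at critical regularity goes back to Donninger \cite{Don17} for the
energy-critical wave equation. Donninger and Wallauch \cite{DW,DW3} established
it for wave maps, see also \cite{Wal,SSW}. These papers treat semilinear
equations on a fixed background.

\subsection{Outline of the proof}
We follow the strategy of \cite{DW}. Its key step is a scale-invariant spacetime
estimate for the linearised flow in similarity coordinates, obtained by
comparison with the free flow. Here such an estimate has a second use, since it
bounds the blue-shift. Throughout, $0\le\alpha\le\frac14$ unless stated
otherwise, so that $E\ge1$ and $W\ge\frac12$.

\subsubsection{Preliminary reductions}
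As in \cite{Chr86}, put $h:=(r\phi)_r$, so that $\phi$ is the mean of $h$ over
$[0,r]$. With $\mu:=2m/r$ and $\omega:=rW_r/W$, the first line of
Eq.~\eqref{bondi} gives
\begin{equation}\label{mu}
(r\mu)_r=\alpha(1-\mu)(h-\phi)^2+2\alpha\sin^2\phi,\qquad
\omega=\frac{\mu-2\alpha\sin^2\phi}{1-\mu}.
\end{equation}
To \emph{each} incoming ray $r_\rho$ we attach the similarity coordinates
\[
\tau:=\log\frac{\rho}{r_\rho(u)},\qquad y:=\frac r{r_\rho(u)},
\]
cf.~\cite{Gar,Chr99}. Let $w:=W/W|_{y=1}$, so that $w(\tau,1)=1$ and
$yw_y=\omega w$. The incoming rays solve $\dot y=y-w$, and the last equation in
\eqref{bondi} becomes
\begin{equation}\label{heq}
h_\tau+(y-w)h_y=\frac wyQ,\qquad Q:=\omega(h-\phi)-\frac{\sin2\phi}{1-\mu}.
\end{equation}
This is an autonomous equation on $y\in[0,1]$, and its stationary solutions are
the self-similar profiles. The time $u$ is recovered from
$du=2\rho e^{-\tau}d\tau/W|_{y=1}$. If the solution exists for all $\tau\geq 0$,
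then $u$ tends to a finite limit $T$ as $\tau\to\infty$.

\subsubsection{The evolution outside the past lightcone}
Away from the axis the problem is one-dimensional, and no smallness of the data
is needed.

\begin{thm}\label{exterior}
For every $B\ge1$ there are $\alpha_0,B_1>0$ with the following property. Let
$0<\alpha\le\alpha_0$ and let $f$ be admissible with $|(rf)'|\le B$. Suppose
that for some $\rho>0$ the solution is smooth on $\{\tau\ge0,\ 0\le y\le1\}$,
that $|h|\le B$ there, and that
\[
\int_0^\infty\left(\alpha^{-1}|\omega(\tau,1)|+|\sin2\phi(\tau,1)|\right)d\tau\le B .
\]
Then it extends uniquely to a smooth solution on $[0,T)\times[0,\infty)$. The
extension satisfies $|h|\le B_1$, $0\le\mu\le\frac14$, $|\omega|\le\frac14$, and
$|\log\partial_Rr_R|\le1$ for $R\ge\rho$.
\end{thm}

\subsubsection{The evolution inside the past lightcone}
The hypotheses of Theorem \ref{exterior} are supplied by the following result.
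From now on $\|\cdot\|_p$ is the norm of $L^p(0,1)$.

\begin{thm}\label{interior}
There are $\varepsilon_0,M>0$ and, for $0<\alpha\le\varepsilon_0$, a stationary
solution $h_\alpha=(y\phi_\alpha)'\in C^\infty[0,1]$ of Eq.~\eqref{heq} with
$\phi_\alpha(1)=\frac\pi2$, for which the following is true. Let
$f\in C^\infty[0,2]$ satisfy $f(0)=0$ and
$\varepsilon:=\|f-\phi_0\|_{BV(0,2)}\le\varepsilon_0$. Then there is a $\rho$
with $|\rho-1|\le M(\varepsilon+\alpha)<\frac12$ such that the solution is
smooth on $\{\tau\ge0,\ 0\le y\le1\}$. Moreover, $|h|\le M$,
$\|h(\tau)-h_\alpha\|_\infty\to0$ as $\tau\to\infty$, and
\begin{equation}\label{strich}
\int_0^\infty\Big(\|y^{\frac14}(\phi-\phi_\alpha)\|_\infty+\|h-h_\alpha\|_1
+\frac{|\omega(\tau,1)|}{\alpha}\Big)d\tau
\le M\|f(\rho\,\cdot)-\phi_\alpha\|_{BV(0,1)} .
\end{equation}
The right-hand side is $O(\varepsilon+\alpha)$.
\end{thm}

The proof has four steps.
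\begin{itemize}
\item Near the axis $\phi/r$ behaves like a radial wave in five dimensions. The
classical descent to one dimension, used for similar purposes in \cite{BDS},
suggests the unknown $H:=h_y+\frac2yh$. It obeys a transport equation without
singular coefficients.
\item The free flow for $H$ has no uniform decay in $L^1$, but it satisfies
Strichartz estimates that are $L^1$ in time. We transfer them to the flow
linearised at $\phi_0$. Instead of constructing the resolvent as in \cite{DW},
we expand the Duhamel formula twice. The only external input specific to wave
maps is the mode stability of $\phi_0$.
\item Gravity changes the transport speed, which costs a derivative. Since
$\omega$ vanishes on the lightcone of $\phi_\alpha$, this error lies in a
weighted space that the Strichartz estimates allow.
\item The Strichartz norms degenerate on the axis. We recover pointwise control
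there from a monotonicity formula, applied in the similarity coordinates of
every ray. Finally, a shooting argument in $\rho$ removes the one unstable mode.
\end{itemize}

\section{Local theory and the exterior region}

\subsection{The transport equation}
Let $D:=\partial_y+\frac2y$ and
\[
\I G(y):=\frac1{y^2}\int_0^yz^2G(z)dz,\qquad
\J G(y):=\frac1{y^2}\int_0^yz(y-z)G(z)dz .
\]
Then $H=Dh$, $h=\I H$, $\phi=\J H$, and
\begin{equation}\label{IJ}
|\I G(y)|+|\J G(y)|\le\frac1y\int_0^yz|G(z)|dz .
\end{equation}
By \eqref{mu}, we may regard $\omega$, $Q$ and $\nu:=y\mu_y$ as functions of
$(\phi,h,\mu,\alpha)$. We apply $D$ to Eq.~\eqref{heq} and use
$D(yh_y)=(yH)_y$, $yh_y=yH-2h$ and $y\phi_y=h-\phi$. The result is
\begin{equation}\label{Heq}
H_\tau+\partial_y\big((y-w)H\big)=w_yH+\frac w{y^2}F,
\end{equation}
where
\[
F:=(1+\omega)Q+(2-4\omega)h+(h-\phi)\partial_\phi Q+\nu\,\partial_\mu Q .
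\]
The kernel of $D$ is spanned by $y^{-2}$, so \eqref{heq} and \eqref{Heq} are
equivalent for solutions that are regular at $y=0$. Along incoming rays
\eqref{Heq} reads
\begin{equation}\label{Hray}
\dot H=(2w_y-1)H+wy^{-2}F .
\end{equation}
The function $F$ is smooth for $\mu<1$ and odd in $(\phi,h)$. Its differential
vanishes at $\phi=h=\mu=0$. Hence
\begin{equation}\label{cubic}
|F|\lesssim(|\phi|+|h|)(\phi^2+h^2+\mu)\quad\text{for }|\phi|,|h|\le1,\ 0\le\mu\le\tfrac12 .
\end{equation}
We also record that
\begin{equation}\label{F0}
F|_{\mu=\alpha=0}=4h\sin^2\phi+2\phi\cos2\phi-\sin2\phi .
\end{equation}
Integrating \eqref{mu} gives
\begin{equation}\label{muint}
\mu=\frac\alpha{yE}\int_0^yE\left[(h-\phi)^2+2\sin^2\phi\right]dz ,
\end{equation}
and $E$ is nondecreasing in $y$. Consequently, if $|h|\le B$ on $[0,y]$ and
$\alpha B^2\le\frac1{12}$, then
\begin{equation}\label{small}
\mu\ge0,\qquad \mu+|\omega|+|y\omega_y|\lesssim\alpha B^2
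\end{equation}
with an absolute constant.

\begin{lem}\label{local}
For $H(0)\in C^\infty[0,1]$, Eq.~\eqref{Heq} has a unique maximal smooth
solution on a strip $[0,S_*)\times[0,1]$. If $S_*<\infty$, then $H$ is
unbounded. If $S<S_*$, then the solutions with nearby smooth data exist on
$[0,S]$ and are uniformly close to $H$.
\end{lem}

\begin{proof}
We have
\[
\frac\phi y=\int_0^1s(1-s)H(sy)ds,\qquad \frac hy=\int_0^1s^2H(sy)ds .
\]
Together with \eqref{bondi} and \eqref{muint}, this shows that
$X:=(\phi/y,h/y,\mu/y^2)$ and $w$ depend smoothly on
$(H,\alpha)\in C^k[0,1]\times[-\frac14,\frac14]$, with values in $C^k[0,1]$. By
the vanishing properties of $F$ and $\omega$, the quotients $F/y^3$ and
$\omega/y^2$ are smooth functions of $(y,X,\alpha)$. Thus \eqref{Heq} has the
form $H_\tau+(y-w[H])H_y=Z[H]$, where $w$ and $Z$ are Lipschitz on bounded
subsets of $C^0$. Moser's inequalities give
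\[
\|w[H]\|_{C^{k+1}}+\|Z[H]\|_{C^k}\le C_k(\|H\|_{C^0})(1+\|H\|_{C^k}).
\]
The speed $y-w$ is negative at $y=0$ and zero at $y=1$, so backward
characteristics stay in $[0,1]$. We integrate along them. The Picard iterates
are bounded in every $C^k$ on a time interval that depends only on
$\|H(0)\|_{C^0}$, and they converge in $C^0$. Gronwall's inequality for the
$C^0$ norm of a difference yields uniqueness and continuous dependence.
\end{proof}

By uniqueness, the solutions attached to different rays agree where they
overlap. The next lemma is standard, and we include it for completeness.

\begin{lem}\label{geom}
A solution of Eq.~\eqref{bondi} that is smooth in $(u,r)$ up to $r=0$ defines a
smooth solution of Eq.~\eqref{EWM}, the axis included.
\end{lem}

\begin{proof}
Eq.~\eqref{bondi} consists of the wave map equation and the $rr$ and angular
components of $Y_{ab}:=R_{ab}-2\alpha\partial_aU\cdot\partial_bU=0$. The
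contracted Bianchi identity then gives $Y_{ur}=0$ and $\partial_r(r^2Y_{uu})=0$.
Since $Y_{uu}=O(r^{-1})$, we obtain $Y=0$.

Let $v$ be constant on incoming rays and equal to $u$ on the axis. Then
$g=-\Omega^2du\,dv+r^2d\sigma_{\mathbb S^2}$, with $\Omega=2r_v=1$ on the axis.
The field equations are invariant under
$(r,\phi,\Omega)(u,v)\mapsto(-r,-\phi,\Omega)(v,u)$. This map sends the Taylor
expansion of our solution along the axis to a formal solution with the same
value of $\phi_r(u,0)$. But if $\phi\sim\sum a_k(u)r^k$, then \eqref{bondi}
expresses $(k^2+k-2)a_k$ through $a_1,\dots,a_{k-1}$. So the two expansions
coincide, and $r/(v-u)$, $\phi/(v-u)$ and $\Omega$ have even expansions in
$v-u$. It follows that $g$ and $U$ are smooth in the coordinates
$t=\frac{u+v}2$, $x=\frac{v-u}2\theta$.
\end{proof}

\subsection{The exterior region}

\begin{proof}[Proof of Theorem \ref{exterior}]
Fix $R>\rho$ and consider the maximal solution in the past of $r_R$. We describe
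it in the coordinates $(\tau,y)$ of $r_\rho$. Suppose that $|h|\le B_1$ up to
some time $u_1<T$, where $B_1\geq 2B$. We take $\alpha_0$ so small, depending on
$B_1$, that \eqref{small} gives $\mu,|\omega|\le\frac14$. For $y\ge1$ we then
have $w\le y^{1/4}$, so exterior rays satisfy $\dot y\ge y-y^{1/4}$. Along such
a ray, for any $\Lambda\ge1$, the substitution $x=\log y$ gives
\begin{equation}\label{rayint}
\int\frac wy\min\{1,\Lambda\log y\}\,d\tau
\le\int_0^\infty\frac{\min\{1,\Lambda x\}}{e^{3x/4}-1}dx\lesssim1+\log\Lambda .
\end{equation}
By \eqref{small} and $|y\phi_y|\le2B_1$,
\begin{align*}
|\omega(\tau,y)|&\le|\omega(\tau,1)|+C\alpha B_1^2\min\{1,\log y\},\\
|\sin2\phi(\tau,y)|&\le|\sin2\phi(\tau,1)|+\min\{1,4B_1\log y\}.
\end{align*}
Since $w/y\le1$, the hypothesis and \eqref{rayint} imply
\[
\int\frac wy|\omega|\,d\tau\lesssim\alpha B_1^2,\qquad
\int\frac wy|\sin2\phi|\,d\tau\le B+C(1+\log B_1).
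\]
We integrate \eqref{heq} along the ray and use
$|Q|\le2B_1|\omega|+2|\sin2\phi|$. This yields
\[
|h|\le3B+C(1+\log B_1)+C\alpha B_1^3 .
\]
The right-hand side is below $B_1/2$ if we first take $B_1$ large and then
$\alpha_0$ small. By continuity, $|h|\le B_1$ for as long as the solution exists
and $u<T$.

In the region $y\ge1$, Eq.~\eqref{Hray} is then linear with bounded
coefficients, so $H$ is bounded there for bounded $\tau$. Since $r_R\ge r_\rho$,
Lemma \ref{local} shows that the solution in the past of $r_R$ exists for all
$u<T$. Finally,
\[
|\log\partial_Rr_R|=\Big|\frac12\int W_r\,du\Big|
=\Big|\int\frac wy\,\omega\,d\tau\Big|\lesssim\alpha B_1^2,
\]
which is at most $1$ for small $\alpha_0$. In particular, these regions exhaust
$[0,T)\times[0,\infty)$ as $R\to\infty$.
\end{proof}

\section{Semigroup theory and the free estimates}

\subsection{The free flow}
For $\alpha=0$ we have $w=1$ and $\mu=0$. Dropping $F$ in \eqref{Heq} leaves
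$G_\tau=\Lf_0G:=\partial_y((1-y)G)$, which is solved by
\[
\Sf_0(\tau)G(y):=e^{-\tau}G\big(1-e^{-\tau}(1-y)\big).
\]
This is a strongly continuous semigroup on $L^2(0,1)$ with
$\|\Sf_0(\tau)\|\le e^{-\tau/2}$. The space $C^\infty[0,1]$ is dense and
invariant, hence a core for the generator. On the critical space $L^1(0,1)$ the
operator norm is $1$ for all $\tau$. The following Strichartz estimates take the
place of decay.

\begin{lem}\label{free}
For $q\in C[0,1]$ and $p\in C^1[0,1]$,
\[
\int_0^\infty\|\I\Sf_0(\tau)q\|_2\,d\tau\le2\|yq\|_1,\qquad
\int_0^\infty\|\I\Sf_0(\tau)p'\|_1\,d\tau\le3\Big\|\frac{y\,p}{1-y}\Big\|_1 .
\]
\end{lem}

\begin{proof}
Minkowski's inequality gives $\|\I G\|_2\le\|(1-y)^{1/2}G\|_1$. With
$z=1-e^{-\tau}(1-y)$, the first integral is therefore at most
\[
\int_0^1|q(z)|(1-z)^{\frac12}\int_0^{-\log(1-z)}e^{\frac\tau2}d\tau\,dz
=2\int_0^1(1-\sqrt{1-z})|q(z)|dz .
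\]
Next, $\Sf_0(\tau)p'=p_\tau'$, where $p_\tau(y):=p(1-e^{-\tau}(1-y))$.
Integration by parts gives $\I p_\tau'=p_\tau-2y^{-2}\int_0^yzp_\tau\,dz$, so
\[
\|\I p_\tau'\|_1\le3\|p_\tau\|_1=3e^\tau\int_{1-e^{-\tau}}^1|p(z)|dz .
\]
Integrating in $\tau$ proves the second estimate.
\end{proof}

\subsection{Spectral analysis of the linearised flow}
Put $h_0:=(y\phi_0)'$, $H_0:=Dh_0$ and $a:=y^2\phi_0'$. A direct computation
gives
\begin{equation}\label{flat}
(1-y)a'=\sin2\phi_0,
\end{equation}
which is the stationary form of \eqref{heq} for $\alpha=0$. By \eqref{F0}, the
linearisation of \eqref{Heq} at $H_0$ is $G_\tau=\Lf G$ with
$\Lf:=\Lf_0+\Lf'$ and
\[
\Lf'G:=\frac{4\sin^2\phi_0}{y^2}\,\I G+\frac{4\phi_0'\sin2\phi_0}{y}\,\J G .
\]
Both coefficients are smooth on $[0,1]$, and $\J G$ is the mean of $\I G$ over
$[0,y]$. Hence
\begin{equation}\label{Lprime}
\|y\Lf'G\|_1\lesssim\|\I G\|_1,\qquad\|\Lf'G\|_2\lesssim\|\I G\|_2 .
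\end{equation}
The operator $\Lf'$ has a bounded kernel, so it is compact on $L^2$. It maps
$L^2$ to $C^0$ and $C^k$ to $C^{k+1}$. Let $\Sf$ be the semigroup generated by
$\Lf$ on $L^2(0,1)$. For smooth $G$, linearising \eqref{heq} gives the
equivalent formula
\begin{equation}\label{IL}
\I\Lf G=(1-y)(\I G)'-\frac{2\cos2\phi_0}{y}\J G .
\end{equation}
We use the following mode stability theorem.

\begin{thm}[\cite{CDX,CDG}]\label{mode}
Let $\Re\lambda\ge0$. If the equation
\[
(1-\xi^2)v''+\Big(\frac2\xi-2(\lambda+1)\xi\Big)v'-\lambda(\lambda+1)v
-\frac{2(1-6\xi^2+\xi^4)}{\xi^2(1+\xi^2)^2}v=0
\]
has a nontrivial solution $v\in C^\infty[0,1]$, then $\lambda=1$.
\end{thm}

Define $G_*:=(yH_0)'$ and
\begin{equation}\label{ell}
\ell(G):=\frac12\int_0^1a\,\I G\,dy=\int_0^1y^2\arctan(1-y)\,G(y)\,dy .
\end{equation}

\begin{prop}\label{spec}
We have $\Lf G_*=G_*$, $\ell(G_*)=1$ and $\ell\circ\Lf=\ell$. The only
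eigenvalue of $\Lf$ with $\Re\lambda\geq0$ is $1$. With $\Pf G:=\ell(G)G_*$,
there is a $c>0$ such that
\[
\|\Sf(\tau)(1-\Pf)G\|_2\lesssim e^{-c\tau}\|G\|_2\qquad(\tau\ge0).
\]
\end{prop}

\begin{proof}
We have $\I G_*=a'$ and $\J G_*=y\phi_0'$. Thus $\Lf G_*=G_*$ follows from
\eqref{IL} and the derivative of \eqref{flat}. Also $\ell(G_*)=a(1)^2/4=1$. Let
$G$ be smooth. We use \eqref{IL}, $(y\J G)'=\I G$ and $\sin2\phi_0(1)=0$, and
integrate by parts:
\[
2\ell(\Lf G)=\int_0^1\big[-((1-y)a)'+\sin2\phi_0\big]\I G\,dy=2\ell(G).
\]
The identity extends to the domain of $\Lf$, since smooth functions form a core.

Suppose $\Lf G=\lambda G$ with $G\neq0$ and $\Re\lambda\ge0$. Then
\[
G(y)=(\lambda-\Lf_0)^{-1}\Lf'G(y)=\int_0^1s^\lambda(\Lf'G)(1-s(1-y))\,ds,
\]
so $G\in C^\infty[0,1]$ by induction. By \eqref{IL}, $e^{\lambda\tau}\J G(y)$
solves the flat wave map equation linearised at $\phi_0$. In Minkowski space
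with $\rho=1$ and $t=u+r$ we have
\[
2-t=e^{-\tau}(2-y),\qquad\xi:=\frac r{2-t}=\frac y{2-y},\qquad\phi_0=2\arctan\xi .
\]
Therefore $v(\xi):=(2-y)^\lambda\J G(y)$ solves the equation in Theorem
\ref{mode}, and $\lambda=1$. The indices of that equation at $\xi=0$ are $1$ and
$-2$, so the eigenspace is spanned by $G_*$. There is no Jordan chain, because
$\ell$ vanishes on the range of $\Lf-1$ while $\ell(G_*)=1$. Hence $\Pf$ is the
spectral projection for $\lambda=1$.

Since $\Lf'$ is compact, the essential growth bound of $\Sf$ is at most
$-\frac12$. The decay estimate now follows from the decomposition of
quasi-compact semigroups, see \cite[Proposition IV.2.12 and Section V.3]{EN}.
\end{proof}

\section{ODE analysis}

Self-similar solutions of Eq.~\eqref{bondi} and their values on the lightcone
are known from \cite{BW00,BW02}. We need one that is quantitatively close to
$\phi_0$, so we give a short construction. A subscript $\alpha$ marks the
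quantities associated with it.

\begin{prop}\label{profile}
For small $\alpha>0$, Eq.~\eqref{Heq} has a stationary solution
$H_\alpha\in C^\infty[0,1]$ with
\[
\|H_\alpha-H_0\|_{C^1}+\|w_\alpha-1\|_{C^1}\lesssim\alpha,\qquad
\omega_\alpha(1)=0,\qquad\phi_\alpha(1)=\frac\pi2 .
\]
\end{prop}

\begin{proof}
Let $\A G(y):=\int_0^1G(1-s(1-y))ds$, so that $\A=(-\Lf_0)^{-1}$. Integrating
the stationary equation from $y$ to $1$ turns it into
\begin{equation}\label{fix}
H=\frac{\A[w'H+wy^{-2}F]}{\A[1-w']}.
\end{equation}
By the proof of Lemma \ref{local}, the right-hand side is a smooth map of
$(H,\alpha)\in C^1\times\R$ into $C^1$ near $(H_0,0)$. Its derivative in $H$ at
that point is the compact operator $\A\Lf'$. Since $0$ is not an eigenvalue of
$\Lf$, the operator $1-\A\Lf'$ is invertible. The implicit function theorem
gives $H_\alpha\in C^1$ and the stated bounds.

We now drop the subscript and put $c:=W(1)$ and $\Pi:=y^2\phi'$. The stationary
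form of \eqref{heq} is
\begin{equation}\label{stat}
E\sin2\phi=(W-cy)\Pi'+W'\Pi .
\end{equation}
From the first line of \eqref{bondi} and from \eqref{stat} we get
\begin{align*}
(y^2W')'&=y(yW)''=\frac{\alpha\Pi^2}{y^2}(yW)'-\frac{2\alpha\Pi}{y}E\sin2\phi\\
&=\alpha\Pi^2\Big(\frac W{y^2}-\frac{W'}y\Big)+2\alpha\Big(c-\frac Wy\Big)\Pi\Pi'
=\alpha\Big[\Big(c-\frac Wy\Big)\Pi^2\Big]' .
\end{align*}
Hence $y^2W'=\alpha(c-W/y)\Pi^2$, as both sides vanish at $y=0$. At $y=1$ this
gives $W'(1)=0$, and then \eqref{stat} gives $\sin2\phi(1)=0$. Since $\phi(1)$
is close to $\phi_0(1)=\frac\pi2$, the two are equal.

Finally, suppose $H\in C^k$. Then $X=(\phi/y,h/y,\mu/y^2)$ and $yX'$ belong to
$C^k$. The functions $F/y^2$ and $\omega/y$ are $y$ times smooth functions of
$(y,X)$, so $F/y^2$ and $w'$ belong to $C^{k+1}$. Because $w'(1)=0$, we can
write $w'H=(1-y)q$ with $q\in C^k$, and therefore $\A[w'H]\in C^{k+1}$. By
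\eqref{fix}, $H\in C^{k+1}$.
\end{proof}

\section{Strichartz estimates}

We now pass from the free flow to the linearised flow. For a pair of source
terms we write
\[
\|(p,q)\|_{\mathcal Y}:=\Big\|\frac{y\,p}{1-y}\Big\|_1+\|yq\|_1 .
\]

\begin{prop}\label{linear}
Let $G,p\in C^1([0,S]\times[0,1])$ and $q\in C([0,S]\times[0,1])$ satisfy
\begin{equation}\label{inhom}
G_\tau=\Lf G+p_y+q .
\end{equation}
Then, with constants independent of $S$,
\begin{align}
\Big|\frac d{d\tau}\ell(G)-\ell(G)\Big|&\lesssim\|(p,q)\|_{\mathcal Y},\label{ellode}\\
\int_0^S\|\I G\|_1d\tau&\lesssim\|yG(0)\|_1+|\ell(G(S))|
+\int_0^S\|(p,q)\|_{\mathcal Y}\,d\tau .\label{linstr}
\end{align}
\end{prop}

\begin{proof}
The weight $\zeta=y^2\arctan(1-y)$ in \eqref{ell} vanishes at both endpoints and
satisfies $|\zeta|+|\zeta'|\lesssim y$. So \eqref{ellode} follows from
$\ell\circ\Lf=\ell$ and an integration by parts. Let $\mathcal R$ be the
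right-hand side of \eqref{linstr}. Solving \eqref{ellode} backwards from
$\tau=S$ gives $\int_0^S|\ell(G)|d\tau\lesssim\mathcal R$.

We split $G=G_1+G_2+G_3$, where
\[
G_1(\tau):=\int_0^\tau\Sf_0(\tau-s)p_y(s)ds,\qquad
G_2(\tau):=\Sf_0(\tau)G(0)+\int_0^\tau\Sf_0(\tau-s)(q+\Lf'G_1)(s)ds .
\]
The second estimate in Lemma \ref{free} gives
$\int_0^S\|\I G_1\|_1d\tau\lesssim\mathcal R$. By \eqref{Lprime}, the first
estimate then gives $\int_0^S\|\I G_2\|_2d\tau\lesssim\mathcal R$. The remainder
satisfies $G_3(\tau)=\int_0^\tau\Sf_0(\tau-s)\Lf'(G_2+G_3)(s)ds$, that is,
\[
G_3(\tau)=\int_0^\tau\Sf(\tau-s)\Lf'G_2(s)ds .
\]
By \eqref{Lprime} its source belongs to $L^1_\tau L^2_y$, and on $L^2$ the stable
part of the flow decays. Proposition \ref{spec} therefore yields
$\int_0^S\|(1-\Pf)G_3\|_2d\tau\lesssim\mathcal R$. For the unstable part, the
first formula in \eqref{ell} gives
\[
|\ell(G_3)|\le|\ell(G)|+\|\I G_1\|_1+\|\I G_2\|_1 .
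\]
Since $\|\I G_3\|_1\lesssim\|(1-\Pf)G_3\|_2+|\ell(G_3)|$, we obtain
\eqref{linstr}.
\end{proof}

\section{Nonlinear theory}

\subsection{A multiplier estimate}
Let $H$ be a smooth solution of Eq.~\eqref{Heq}, with speed $w$. For a function
$G(\tau,y)$ we define
\[
N:=\|yG\|_1,\qquad b:=\|w(1-y)G\|_1,\qquad
d:=|\I G|+|\J G|+\frac1y\int_0^y(|\I G|+|\J G|)dz .
\]

\begin{lem}\label{mult}
Suppose $|\omega|+|y\omega_y|\le\vartheta\le\frac14$ for $0\le y\le1$. Then
$y^{1/4}\le w\le y^{-1/4}$, $|w-1|\lesssim\vartheta y^{-1/4}$, and
\begin{align}
\int_0^1d\,dy+\int_0^1\frac{w\,d}{y}dy+\|y^{\frac14}\J G\|_\infty&\lesssim b,\label{hardy}\\
\|((w-1)G,\,w_yG)\|_{\mathcal Y}&\lesssim\vartheta b+|\omega(\tau,1)|N .\label{shift}
\end{align}
If $G\in C^1$ solves $G_\tau+\partial_y((y-w)G)=w_yG+\mathcal F$, then for
almost every $\tau$
\begin{equation}\label{energy}
N'+\tfrac34b\le\|yw_yG\|_1+\|y\mathcal F\|_1 .
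\end{equation}
\end{lem}

\begin{proof}
From $yw_y=\omega w$ we get $(z/y)^{1/4}\le w(y)/w(z)\le(y/z)^{1/4}$ for
$z\le y$. This and $w(1)=1$ give the pointwise bounds. By \eqref{IJ},
\[
d(y)\le\int_0^y\frac zy\Big(1+\log\frac yz\Big)|G(z)|dz
\lesssim\int_0^y\Big(\frac zy\Big)^{\frac34}|G(z)|dz .
\]
Hence $\int_0^1 w\,d\,\frac{dy}y\lesssim\int_0^1 w(z)(1-\sqrt z)|G(z)|dz\le b$.
We also have $w/y\ge1$ and
$y^{1/4}|\J G(y)|\le\int_0^1z^{1/4}(1-z)|G|dz\le b$. This proves \eqref{hardy}.

For $y\le\frac12$ we have $y|w-1|+y|w_y|\lesssim\vartheta w$. For $y\ge\frac12$
we have $w\simeq1$ and $|\omega(y)|\le|\omega(1)|+2\vartheta(1-y)$, so
\[
\frac{|w-1|}{1-y}+|w_y|\lesssim|\omega(1)|+\vartheta(1-y).
\]
This proves \eqref{shift}.

To obtain \eqref{energy}, multiply the equation by $y\operatorname{sgn}G$ and
integrate. The boundary terms vanish because $w(1)=1$, and
$w-y\ge w(1-y^{3/4})\ge\frac34w(1-y)$.
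\end{proof}

\subsection{Control near the axis}
Consider the quantity
\[
n(\tau,y):=\frac1y\int_0^yz|H(\tau,z)|dz=\frac1r\int_0^r|r'h_r+2h|\,dr' .
\]
It is continuous, vanishes on the axis, and does not depend on the ray that
defines the coordinates. By \eqref{IJ}, $|h|+|\phi|\le n$.

\begin{lem}\label{axis}
There is a $\kappa_0>0$ with the following property. Let $H$ be a smooth
solution on $[0,S)\times[0,1]$, and let $0<\eta\le\frac12$ and
$0<\kappa<\kappa_0$. Suppose $n\le\kappa$ on $\{0\}\times[0,\eta]$ and on
$[0,S)\times\{\eta\}$. Then $n\le\kappa$ on $[0,S)\times[0,\eta]$, and $n$ is
nonincreasing along incoming rays in this strip.
\end{lem}

\begin{proof}
Consider a piece of an incoming ray such that $n\le\kappa_0$ between the ray and
the axis. We pass to the similarity coordinates of this ray and apply Lemma
\ref{mult} with $G=H$ and $\mathcal F=wy^{-2}F$. Then $N$ is the value of $n$ on
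the ray, and $\vartheta\lesssim\kappa_0^2$ by \eqref{small}. By \eqref{cubic}
and \eqref{hardy}, $\|y\mathcal F\|_1\lesssim\kappa_0^2b$. By \eqref{mu},
\eqref{muint} and \eqref{hardy},
\[
|\omega(\tau,1)|\lesssim\kappa_0\big(\|h\|_1+\|\phi\|_1+|\phi(\tau,1)|\big)\lesssim\kappa_0b .
\]
So \eqref{shift} and \eqref{energy} give $N'+\frac34b\le C\kappa_0^2b$. Thus
$N'\le0$ if $\kappa_0$ is small.

We return to the original coordinates. Traced backwards, each ray in the strip
reaches $\tau=0$ or $y=\eta$. As long as $n\le\kappa_0$ in the strip, the
monotonicity therefore improves this bound to $n\le\kappa$. A continuity
argument completes the proof.
\end{proof}

\begin{lem}\label{persist}
In the situation of Lemma \ref{axis}, with $\kappa_0$ small enough, suppose that
$S<\infty$, that $h$ is bounded, and that $\mu,|\omega|\le\frac14$. Then $H$ is
bounded on $[0,S)\times[0,1]$.
\end{lem}

\begin{proof}
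Since $\dot y=y-w\le0$, rays in the region $y\ge\eta$ have stayed there since
$\tau=0$. So \eqref{Hray} bounds $H$ in that region. For $y\le\eta$ put
$Z:=y^{1/2}|H|$ and $\bar Z(\tau):=\sup_{y\le\eta}Z(\tau,y)$. By \eqref{IJ},
$|h|+|\phi|\le y^{1/2}\bar Z$. Hence \eqref{Hray}, \eqref{cubic} and
\eqref{small} give
\[
\dot Z\le\frac wy\Big(-\frac12Z+C\kappa_0^2\bar Z\Big)
\]
along rays. If $C\kappa_0^2<\frac12$, a positive maximum of $Z$ over
$[0,\tau]\times[0,\eta]$ must be attained at $\tau=0$ or at $y=\eta$. Thus $Z$
is bounded. It follows that $|h|+|\phi|\lesssim y^{1/2}$,
$\mu+|\omega|\lesssim y$, $w\simeq1$ and $|F|\lesssim y^{3/2}$, with constants
that depend on the solution. Now \eqref{Hray} gives
$|dH/dy|\lesssim|H|+y^{-1/2}$ along rays in $y\le\eta$, and the claim follows.
\end{proof}

\subsection{The a priori estimate}
From now on $G:=H-H_\alpha$, and $N,b,d$ refer to this function. Subtracting the
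stationary equation from \eqref{Heq} gives
$G_\tau+\partial_y((y-w)G)=w_yG+\mathcal F$, where
\[
\mathcal F=(w-w_\alpha)H_\alpha'+2(w_y-w_\alpha')H_\alpha+y^{-2}(wF-w_\alpha F_\alpha).
\]
Equivalently, $G$ solves \eqref{inhom} with
\[
p:=(w-1)G,\qquad q:=w_yG+\mathcal F-\Lf'G .
\]

\begin{lem}\label{remainder}
Let $\alpha$ and $\kappa$ be sufficiently small. If $\|\I G\|_\infty\le\kappa$
and $N\le1$ on a time interval, then on that interval
\[
|\omega(\tau,1)|\lesssim\alpha b,\qquad
\|(p,q)\|_{\mathcal Y}\lesssim(\alpha+\kappa)b,\qquad
N'+\tfrac12b\le C\|\I G\|_1 .
\]
\end{lem}

\begin{proof}
The function $h$ is bounded by an absolute constant, so Lemma \ref{mult} applies
with $\vartheta\lesssim\alpha$. By \eqref{mu},
\[
\big|\partial_y(y(\mu-\mu_\alpha))+\alpha(h-\phi)^2(\mu-\mu_\alpha)\big|
\lesssim\alpha(|\I G|+|\J G|).
\]
The second term on the left has a favourable sign. Integration gives
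\[
|\mu-\mu_\alpha|+|\omega-\omega_\alpha|
\lesssim\alpha|\J G|+\frac\alpha y\int_0^y(|\I G|+|\J G|)dz\le\alpha d .
\]
We evaluate this at $y=1$ and use $\omega_\alpha(1)=0$ and \eqref{hardy}. The
first claim follows. By \eqref{shift}, we then have
$\|(p,w_yG)\|_{\mathcal Y}\lesssim\alpha b$.

Next, $\partial_y(w/w_\alpha)=(w/w_\alpha)(\omega-\omega_\alpha)/y$ and
$w_\alpha\simeq1$. By \eqref{hardy},
\[
\|w-w_\alpha\|_\infty\lesssim\alpha b,\qquad
\|y(w_y-w_\alpha')\|_1=\|w\omega-w_\alpha\omega_\alpha\|_1\lesssim\alpha b .
\]
This handles the first two terms of $\mathcal F$. For the third we write
\[
\frac{wF-w_\alpha F_\alpha}{y}-y\Lf'G
=(w-w_\alpha)\frac{F_\alpha}y+\frac wy\big(F-F_\alpha-y^2\Lf'G\big)+y(w-1)\Lf'G .
\]
The first summand is $O(\alpha b)$, because $|F_\alpha|\lesssim y^3$. The last
is $O(\alpha d)$. For the middle one, recall that $y^2\Lf'G$ is the differential
of $F$ at $(\phi_0,h_0,0,0)$ applied to $(\J G,\I G,0,0)$. Both
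$(\phi,h,\mu,\alpha)$ and $(\phi_\alpha,h_\alpha,\mu_\alpha,\alpha)$ lie within
$O(\alpha+\kappa)$ of that point, and $|\mu-\mu_\alpha|\lesssim\alpha d$. The
mean value theorem gives $|F-F_\alpha-y^2\Lf'G|\lesssim(\alpha+\kappa)d$. By
\eqref{hardy}, we conclude that
$\|y(\mathcal F-\Lf'G)\|_1\lesssim(\alpha+\kappa)b$. This proves the second
claim. The third follows from \eqref{energy} and \eqref{Lprime}.
\end{proof}

We abbreviate $\ell(\tau):=\ell(G(\tau))$.

\begin{prop}\label{apriori}
There is a $\delta_0>0$ with the following property. Let
$0<\alpha\le\delta\le\delta_0$, and let $H$ be a smooth solution on
$[0,S)\times[0,1]$ with
\begin{equation}\label{hyp}
\sup_{0<y\le1}\frac1y\int_0^yz|G(0,z)|dz\le\delta,\qquad
\sup_{0\le\tau<S}|\ell(\tau)|\le\delta .
\end{equation}
Then $\|\I G\|_\infty\lesssim\delta^{1/2}$, and for all $\tau_1<S$
\begin{equation}\label{closed}
N(\tau_1)+\int_0^{\tau_1}b\,d\tau\lesssim N(0)+|\ell(\tau_1)|,\qquad
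\int_0^{\tau_1}|\ell'-\ell|\,d\tau\lesssim\delta^{\frac32}.
\end{equation}
Moreover, the hypotheses of Lemma \ref{axis} hold for some
$\eta\simeq\delta^{1/2}$, and $H$ is bounded if $S<\infty$.
\end{prop}

\begin{proof}
Let $C_1\ge2$ be a constant to be chosen, and suppose $N\le C_1\delta$ on
$[0,\tau_1]$. Put $\eta:=(C_1\delta)^{1/2}$. In what follows we only need $\eta$
to be smaller than an absolute constant, and no implicit constant depends on
$C_1$.

Since $H_\alpha$ is bounded, $n\lesssim\eta+\delta$ on $\{0\}\times[0,\eta]$ and
$n\lesssim\eta+N/\eta$ on $[0,\tau_1]\times\{\eta\}$. Both bounds are $O(\eta)$.
Lemma \ref{axis} gives $|h|\lesssim\eta$, and hence $|\I G|\lesssim\eta$, for
$y\le\eta$. For $y\ge\eta$ we have $|\I G|\le N/y\le\eta$. So Lemma
\ref{remainder} applies with $\kappa\lesssim\eta$. Combining it with
\eqref{linstr} yields
\[
N(\tau_1)+\int_0^{\tau_1}b\,d\tau
\lesssim N(0)+\int_0^{\tau_1}\|\I G\|_1d\tau
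\lesssim N(0)+|\ell(\tau_1)|+\eta\int_0^{\tau_1}b\,d\tau .
\]
We absorb the last term and obtain the first estimate in \eqref{closed}. By
\eqref{hyp}, $N(\tau_1)\le C_2\delta$ with an absolute constant $C_2\geq 1$. We
choose $C_1=2C_2$ and then $\delta_0$ small. By continuity, the assumption
$N\le C_1\delta$ holds on all of $[0,S)$. The second estimate in \eqref{closed}
follows from \eqref{ellode} and Lemma \ref{remainder}. The boundedness of $H$
follows from Lemma \ref{persist}.
\end{proof}

\subsection{Variation of the lightcone}
The blowup time is not known in advance. We vary the ray instead, and use a
shooting argument of Wa\.zewski type.

\begin{lem}\label{shoot}
Let $f$ and $\varepsilon$ be as in Theorem \ref{interior}, with
$\varepsilon+\alpha$ sufficiently small. Then there are $\rho$ and $\delta$ with
$|\rho-1|\le\delta\simeq\varepsilon+\alpha$ such that the solution attached to
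$r_\rho$ exists for all $\tau\ge0$ and satisfies \eqref{hyp} with $S=\infty$.
\end{lem}

\begin{proof}
Let $H_f:=D((rf)')$, and note that $H_0$ is defined and smooth on $[0,2]$. The
data for the ray $r_\rho$ are
\[
G(0,y)=\rho(H_f-H_0)(\rho y)+\big[\rho H_0(\rho y)-H_0(y)\big]+\big[H_0(y)-H_\alpha(y)\big].
\]
The function $(r(f-\phi_0))'$ vanishes at $r=0$ and has variation $\varepsilon$
on $[0,2]$. So the first term contributes at most $3\varepsilon$ to the first
supremum in \eqref{hyp}. The second term equals $(\rho-1)G_*+O((\rho-1)^2)$ and
the third is $O(\alpha)$, both uniformly in $y$. Put
$\sigma:=M_0(\varepsilon+\alpha)$ and $\delta:=M_0\sigma$, with a large absolute
constant $M_0$. If $\varepsilon+\alpha$ is small, then for every
$\rho\in[1-\sigma,1+\sigma]$ the first condition in \eqref{hyp} holds and
\[
|\ell(0)-(\rho-1)|\le\sigma/4 .
\]

Let $[0,S_\rho)$ be the largest interval on which the solution exists and
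$|\ell|<\delta$. Define
\[
I_\pm:=\{\rho\in[1-\sigma,1+\sigma]:\ \pm\ell(\tau)>\sigma/2\text{ for some }\tau<S_\rho\}.
\]
These sets are relatively open by Lemma \ref{local}, and $1\pm\sigma\in I_\pm$.
They are also disjoint. Indeed, if $\pm\ell(\tau_1)>\sigma/2$ and
$\tau_1<\tau<S_\rho$, then \eqref{closed} gives
\[
\pm e^{\tau_1-\tau}\ell(\tau)\ge\sigma/2-C\delta^{\frac32}>0 .
\]
By connectedness, some $\rho$ lies in neither set. For this $\rho$ we have
$|\ell|\le\sigma/2$ on $[0,S_\rho)$. If $S_\rho$ were finite, Proposition
\ref{apriori} and Lemma \ref{local} would continue the solution past $S_\rho$
with $|\ell|<\delta$. Hence $S_\rho=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interior}]
Take $\rho$ from Lemma \ref{shoot}. Proposition \ref{apriori} shows that $h$ is
bounded by an absolute constant and that $b\in L^1(0,\infty)$. Choose
$\tau_j\to\infty$ with $b(\tau_j)\to0$. Since
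$|\ell|\le\|\I G\|_1\lesssim b$, the estimate \eqref{closed} gives
\[
\int_0^\infty b\,d\tau\lesssim N(0)\le3\|f(\rho\,\cdot)-\phi_\alpha\|_{BV(0,1)}
\lesssim\varepsilon+\alpha .
\]
Now \eqref{strich} follows from \eqref{hardy} and Lemma \ref{remainder}.

It remains to prove convergence. For $y\ge\frac12$ we have $|w_y|\lesssim\alpha$,
so Eq.~\eqref{Hray} is damped there. Hence $|G|\le C_f$ on
$[0,\infty)\times[\frac12,1]$, where $C_f$ depends on $f$. This gives
$N\le b/s+C_fs$ for $0<s<\frac12$, and thus $N(\tau_j)\to0$. By Lemma
\ref{remainder}, $N'\le Cb$, which is integrable. Therefore $N(\tau)\to0$ as
$\tau\to\infty$.

Let $\eta'>0$ be small. For $y\ge\eta'$ we have $|\I G|\le N/\eta'\to0$. Since
$\dot y\le y-y^{1/4}$, a ray spends only a bounded time in $0<y\le\eta'$. On
entering this region it has $n\le C\eta'+N/\eta'$. By the monotonicity in Lemma
\ref{axis},
\[
\limsup_{\tau\to\infty}\ \sup_{y\le\eta'}|h|\lesssim\eta' .
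\]
As $|h_\alpha|\lesssim y$ and $\eta'$ is arbitrary,
$\|h(\tau)-h_\alpha\|_\infty\to0$.
\end{proof}

\section{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{interior}. Since $\phi_\alpha(1)=\frac\pi2$, the estimate
\eqref{strich} verifies the hypotheses of Theorem \ref{exterior}, after
enlarging $B$ by an absolute constant. With Lemma \ref{geom}, we obtain a smooth
solution of Eq.~\eqref{EWM} on $\mathcal M=\{0\le u<T\}$. Assertion (ii) is
contained in Theorem \ref{interior}. By \eqref{EWM},
\[
R_{ab}R^{ab}=4\alpha^2(\partial^a\phi\,\partial_a\phi)^2+\frac{8\alpha^2\sin^4\phi}{r^4}.
\]
Since $\phi\to\frac\pi2$ along $r_\rho$, this proves (i).

We turn to the behaviour at infinity. Below, constants may depend on $f$. Put
$\beta(u):=W(u,r_\rho(u))\,r_\rho(u)^{-1/4}$. Because $|\omega|\le\frac14$ and
$r_\rho'=-W/2$,
\[
W(u,r)\le\beta(u)r^{\frac14}\quad\text{for }r\ge r_\rho(u),\qquad
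\int_0^T\beta\,du=\tfrac83\rho^{\frac34}.
\]
It follows that $R^{3/4}-\rho^{3/4}\le r_R(u)^{3/4}\le R^{3/4}$ for $R\ge\rho$.
Along $r_R$ we have $|dh/du|=W|Q|/(2r)\lesssim\beta r^{-3/4}$. For large $R$ we
integrate this and use that $f$ is admissible. Since $h$ is bounded, we obtain
\[
|h-k\pi|\lesssim(1+r)^{-\frac34}\quad\text{on }\mathcal M .
\]
Taking means gives the same bound for $\phi-k\pi$. By \eqref{muint}, $2m=r\mu$
is bounded. The bound on $\mu$ is part of Theorem \ref{exterior}. No sphere of
symmetry is trapped, because $r$ increases along every outgoing cone. This
proves (iii).

We now have $|\omega|\lesssim1/r$ by \eqref{mu}. Hence
$W(u,r)\lesssim W(u,2)$ for $r\ge2$, and so $W(u,r)\lesssim\beta(u)$ for all
$r\ge r_\rho(u)$. In the coordinates $(u,R)$ the metric reads
\[
g=-2E\,\partial_Rr_R\,du\,dR+r^2d\sigma_{\mathbb S^2}.
\]
For $R\ge2$, the affine length of the ray $r_R$ in $\mathcal M$ is therefore
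\[
\int_0^T\frac{E(u,r_R(u))\,\partial_Rr_R(u)}{E(0,R)}\,du
\lesssim\int_0^T\beta\,du .
\]
Here we used $E(0,R)\ge1$, $E\le\frac43W$ and $|\log\partial_Rr_R|\le1$. This
proves (iv), once we know that $\mathcal M$ is maximal.

The functions $u$ and $R$ are nondecreasing along future-directed causal curves,
and the sets $\{u\le u_0,\ R\le R_0\}$ with $u_0<T$ are compact. So $\mathcal M$
is a globally hyperbolic development of the initial cone. Suppose it were
properly contained in another one. Then some future-directed timelike curve in
$\mathcal M$ would end at a point $P\notin\mathcal M$, and the causal past
$J^-(P)$ would be compact. Along this curve, $R\to\infty$ or $u\to T$.

In the first case, $J^-(P)$ contains points of the initial cone with arbitrarily
large $r$, which contradicts compactness. In the second case, $J^-(P)$ contains
the whole axis. Every ray $r_R$ with $R<\rho$ reaches the axis before time $T$,
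because $\dot y\le y-y^{1/4}$. Thus $J^-(P)$ contains all these rays and, being
closed, also $r_\rho$. By (i), $R_{ab}R^{ab}$ is unbounded on $r_\rho$, which
again contradicts compactness. Hence $\mathcal M$ is maximal.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDS} P.~Biernat, R.~Donninger, B.~Sch\"orkhuber, \emph{Hyperboloidal
similarity coordinates and a globally stable blowup profile for supercritical
wave maps}, arXiv:1707.09812.
\bibitem{BW00} P.~Bizo\'n, A.~Wasserman, \emph{Self-similar spherically
symmetric wave maps coupled to gravity}, Phys. Rev. D 62 (2000), 084031.
\bibitem{BW02} P.~Bizo\'n, A.~Wasserman, \emph{On the existence of self-similar
spherically symmetric wave maps coupled to gravity}, Class. Quantum Grav. 19
(2002), 3309--3321.
\bibitem{Chr84} D.~Christodoulou, \emph{Violation of cosmic censorship in the
gravitational collapse of a dust cloud}, Comm. Math. Phys. 93 (1984), 171--195.
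\bibitem{Chr86} D.~Christodoulou, \emph{The problem of a self-gravitating scalar
field}, Comm. Math. Phys. 105 (1986), 337--361.
\bibitem{Chr93} D.~Christodoulou, \emph{Bounded variation solutions of the
spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math.
46 (1993), 1131--1220.
\bibitem{Chr94} D.~Christodoulou, \emph{Examples of naked singularity formation
in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994),
607--653.
\bibitem{Chr99} D.~Christodoulou, \emph{The instability of naked singularities
in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999),
183--217.
\bibitem{Chr99b} D.~Christodoulou, \emph{On the global initial value problem and
the issue of singularities}, Class. Quantum Grav. 16 (1999), A23--A35.
\bibitem{CDG} O.~Costin, R.~Donninger, I.~Glogi\'c, \emph{Mode stability of
self-similar wave maps in higher dimensions}, Comm. Math. Phys. 351 (2017),
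959--972.
\bibitem{CDX} O.~Costin, R.~Donninger, X.~Xia, \emph{A proof for the mode
stability of a self-similar wave map}, Nonlinearity 29 (2016), 2451--2473.
\bibitem{Don11} R.~Donninger, \emph{On stable self-similar blowup for
equivariant wave maps}, Comm. Pure Appl. Math. 64 (2011), 1095--1147.
\bibitem{Don17} R.~Donninger, \emph{Strichartz estimates in similarity
coordinates and stable blowup for the critical wave equation}, Duke Math. J. 166
(2017), 1627--1683.
\bibitem{DM} R.~Donninger, F.~Moscatelli, \emph{Blowup stability of wave maps
without symmetry}, arXiv:2601.19516.
\bibitem{DSA} R.~Donninger, B.~Sch\"orkhuber, P.~C.~Aichelburg, \emph{On stable
self-similar blow up for equivariant wave maps: the linearized problem}, Ann.
Henri Poincar\'e 13 (2012), 103--144.
\bibitem{DW} R.~Donninger, D.~Wallauch, \emph{Optimal blowup stability for
supercritical wave maps}, arXiv:2201.11419.
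\bibitem{DW3} R.~Donninger, D.~Wallauch, \emph{Optimal blowup stability for
three-dimensional wave maps}, arXiv:2212.08374.
\bibitem{EN} K.-J.~Engel, R.~Nagel, \emph{One-parameter semigroups for linear
evolution equations}, Springer, 2000.
\bibitem{Gar} D.~Garfinkle, \emph{Choptuik scaling in null coordinates}, Phys.
Rev. D 51 (1995), 5558--5561.
\bibitem{GHJ} Y.~Guo, M.~Had\v zi\'c, J.~Jang, \emph{Naked singularities in the
Einstein-Euler system}, Ann. PDE 9 (2023), no.~4.
\bibitem{Husa} S.~Husa, C.~Lechner, M.~P\"urrer, J.~Thornburg, P.~C.~Aichelburg,
\emph{Type II critical collapse of a self-gravitating nonlinear $\sigma$ model},
Phys. Rev. D 62 (2000), 104007.
\bibitem{Lech} C.~Lechner, J.~Thornburg, S.~Husa, P.~C.~Aichelburg, \emph{A new
transition between discrete and continuous self-similarity in critical
gravitational collapse}, Phys. Rev. D 65 (2002), 081501.
\bibitem{RSR} I.~Rodnianski, Y.~Shlapentokh-Rothman, \emph{Naked singularities
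for the Einstein vacuum equations: the exterior solution}, Ann. of Math. 198
(2023), 231--391.
\bibitem{SSW} A.~Sanwal, B.~Sch\"orkhuber, D.~Wallauch, \emph{Stability of
global self-similar solutions to the cubic wave equation and the wave maps
equation}, arXiv:2607.02493.
\bibitem{Sha} J.~Shatah, \emph{Weak solutions and development of singularities
of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988), 459--469.
\bibitem{Singh} J.~Singh, \emph{High regularity waves on self-similar naked
singularity interiors: decay and the role of blue-shift}, preprint, 2024.
\bibitem{TS} N.~Turok, D.~Spergel, \emph{Global texture and the microwave
background}, Phys. Rev. Lett. 64 (1990), 2736--2739.
\bibitem{Wal} D.~Wallauch, \emph{On Strichartz estimates and optimal blowup
stability of supercritical wave equations}, arXiv:2411.15939.
\bibitem{Zheng} W.~Zheng, \emph{Nonlinear stability of continuously self-similar
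naked singularities for the Einstein-scalar field equations I: main results},
arXiv:2605.16235.
\end{thebibliography}
\end{document}
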